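\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\SOL}{SOL}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\DP}{dp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\entw}{entw}
\newcommand{\xcp}{\xc_{\mathrm{psd}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ent}{\mathsf{H}}

\title{Linear and Semidefinite Formulations of Weighted CSPs:\\ Instance Optimality of Dynamic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

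\begin{document}
\maketitle

\begin{abstract}\noindent
A Weighted CSP (WCSP) can be solved by optimizing over its marginal polytope or, dually, over its super-reparametrizations. Dynamic programming on tree decompositions gives a linear description of both sets. We show that no linear or semidefinite program does substantially better. For every fixed hypergraph, every domain and every choice of hard constraints, the smallest linear description of the marginal polytope has the size of the smallest dynamic-programming table, up to a constant factor. The same holds for the matrix order of the smallest semidefinite description, up to a polylogarithmic factor. The lower bounds survive a small constant additive error. It follows that the exact size exponent, for linear and semidefinite programs alike, is the treewidth plus one in terms of the domain size and the entropic width in terms of the number of allowed tuples. The main new ingredient is a nonnegative WCSP that is not a sum of squares of local functions. We construct one for every family of variable sets that contains no tree decomposition.
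\end{abstract}

\section{Introduction}

The \emph{weighted constraint satisfaction problem (WCSP)} asks for an assignment that satisfies given hard constraints and maximizes a sum of local weight functions. This is linear optimization over the \emph{marginal polytope}, the convex hull of the indicator vectors of the feasible assignments~\cite{WJ}. The basic linear programming (LP) relaxation, whose dual minimizes an upper bound over reparametrizations~\cite{Werner}, usually leaves a gap. The classical way to close the gap is to add one weight function for each bag of a tree decomposition. The resulting LP has one variable per entry of a dynamic-programming table~\cite{WJ,KK}. When the hard constraints are sparse, the table can be made much smaller by treating different solutions with different decompositions~\cite{Marx,ANS}.

Another way is to minimize the upper bound over \emph{super-reparametrizations}, i.e., changes of weights that do not decrease the objective of any assignment~\cite{KP}. Dlask, Werner and de Givry~\cite{DWG} developed this approach and noted that these changes form the dual cone of the marginal polytope. Their LP is exact and stores no additional weight functions, but it has one inequality per assignment. This raises a general question. Can auxiliary variables, or semidefinite constraints, yield an exact formulation that is much smaller than the dynamic program?

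For restricted models, the answer is known to be negative. The Sherali--Adams level needed on a given structure is governed by its treewidth~\cite{CRZ}, and the power of local consistency on a family of variable sets is governed by the tree decompositions that the family contains~\cite{GS}. The size exponent of monotone arithmetic circuits is the treewidth plus one~\cite{KPR}. For sparse constraints, Fan, Koutris and Zhao~\cite{FKZ} showed that the exponent of tropical circuits is the entropic width; see also~\cite{BV}. These circuit arguments read a decomposition off the gates of the circuit, which has no counterpart for a general convex program.

General programs are studied under the name of \emph{extended formulations}~\cite{Yan,FMPTW,GPT}. Lower bounds exponential in the treewidth are known for Boolean problems on graphs from a proper minor-closed class~\cite{AFHMS} and for suitably chosen feasible sets~\cite{FMP}. Lifting theorems turn degree lower bounds into size lower bounds~\cite{KMR,LRS}, and exponential or nearly exponential bounds on semidefinite programs were obtained recently~\cite{KL,BI}. These results concern particular hard families, and the lifting theorems lose a constant factor in the exponent. They do not determine the size needed for a given set of constraints.

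In this paper, we determine this size for every set of hard constraints on a fixed hypergraph with $n$ variables. Let $P(A)$ be the marginal polytope of a CSP~$A$. Let $\DP(A)$ be the least number of partial assignments such that each solution of~$A$ can be assembled from them along some tree decomposition. Writing $\xc$ and $\xcp$ for the least size of a linear and a semidefinite description, we prove (Theorem~\ref{th:main}) that
\begin{equation}\label{eq:main}
c\,\DP(A)\le \xc(P(A))\le c'\DP(A)
\qquad\text{and}\qquad
\xcp(P(A))\ge \frac{c\,\DP(A)}{\log^n(2\DP(A))},
\end{equation}
where $c,c'>0$ depend only on the hypergraph. This has the following consequences:
\begin{itemize}
\item On a fixed hypergraph, semidefinite programming saves at most a polylogarithmic factor over linear programming, whatever the hard constraints are.
\item Without hard constraints, treewidth~$w$ and domain~$D$ require $\Theta(|D|^{w+1})$ linear inequalities, or a semidefinite matrix of order $|D|^{w+1-o(1)}$. If all arities are at most~$w$, the same lower bounds hold for every set of super-reparametrizations that closes the gap.
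\item If every two variables share a scope, listing all solutions is an optimal LP up to a constant factor.
\item With $N$ allowed tuples, the worst-case size of both kinds of program is $N^{\entw+o(1)}$, where $\entw$ is the entropic width.
\end{itemize}
The constants are very large, so the results concern large domains rather than many variables.

\paragraph*{Structure}
After fixing notation in~\S\ref{se:notation}, we define the programs and the quantity $\DP(A)$ in~\S\ref{se:bounding}. There we also associate with~$A$ a family of variable sets that contains no tree decomposition. For each such family, \S\ref{se:gadget}~constructs a nonnegative WCSP with no local sum-of-squares certificate. In~\S\ref{se:lifting}, we show that random relabelings of this WCSP have no small certificates of any kind. The main theorem and its corollaries are in~\S\ref{se:main}.

\section{Notation}\label{se:notation}

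We mostly follow~\cite{DWG}. Fix a set~$V$ of $n\ge1$ \emph{variables} and a set~$C$ of non-empty \emph{scopes} $S\subseteq V$ that cover~$V$. Unless stated otherwise, constants in $O$, $\Omega$ and $\Theta$ depend only on $(V,C)$. The \emph{domain}~$D$ is an arbitrary finite set. A \emph{partial assignment} is a map $a\in D^J$ with $J\subseteq V$, and $x[J]$ denotes the restriction of~$x$ to~$J$.

The set of \emph{tuples} is $T=\{(S,k)\mid S\in C,\ k\in D^S\}$. For $x\in D^V$, the vector $\phi(x)\in\{0,1\}^T$ indicates the tuples $(S,x[S])$. A \emph{CSP} is a set $A\subseteq T$ of allowed tuples, and $\SOL(A)$ is the set of assignments that use only allowed tuples. The letter~$A$ will always denote a satisfiable CSP. For weights $f\in\R^T$, put
\[
\opt_A(f)=\max_{x\in\SOL(A)}\langle f,\phi(x)\rangle,
\qquad
B_A(f)=\sum_{S\in C}\ \max_{k:\,(S,k)\in A}f_S(k).
\]
Clearly $B_A(f)\ge\opt_A(f)$. The marginal polytope and its dual cone are
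\[
P(A)=\conv\phi(\SOL(A)),\qquad
M^*(A)=\{d\in\R^T\mid \langle d,\phi(x)\rangle\ge0\ \ \forall x\in\SOL(A)\}.
\]
The super-reparametrizations of~$f$ are the elements of $f+M^*(A)$.

In the \emph{primal graph} $G=(V,E)$, two variables are adjacent if they share a scope. A \emph{tree decomposition} is a tree whose nodes carry subsets of~$V$, called \emph{bags}, such that each edge of~$G$ lies in a bag and the bags containing any given variable form a non-empty subtree. Every clique of~$G$, and hence every scope, lies in a bag. The \emph{treewidth} is the least possible size of the largest bag, minus one.

We will use the \emph{orthogonal decomposition}~\cite{ES}. A vector-valued function~$u$ of independent uniform coordinates~$z$ can be written as $u=\sum_\alpha u_\alpha$, where $\alpha$ ranges over sets of coordinates and
\begin{equation}\label{eq:ES}
u_\alpha=\sum_{\beta\subseteq\alpha}(-1)^{|\alpha-\beta|}\,\E\bigl[u\bigm| z[\beta]\bigr].
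\end{equation}
Components with different indices are orthogonal, even if they come from different functions. If $u$ does not depend on some coordinate in~$\alpha$, then $u_\alpha=0$.

\section{Bounding the WCSP Optimal Value by Convex Programs}\label{se:bounding}

\subsection{Relaxations and Sets of Super-Reparametrizations}

\begin{definition}
A \emph{semidefinite description of size} $r\ge1$ of a non-empty set $Q\subseteq\R^T$ is an affine space~$\mathcal L$ of pairs $(u,Y)$, with $Y$ a symmetric $r\times r$ matrix, such that
\[
Q=\{u\mid (u,Y)\in\mathcal L\text{ for some }Y\succeq0\}.
\]
It is \emph{linear} if $Y$ is diagonal throughout~$\mathcal L$. The least sizes are denoted by $\xcp(Q)$ and $\xc(Q)$, respectively.
\end{definition}

Thus the size of a linear description is its number of inequalities. A description may depend on~$A$ in any way, but it must serve all weights. The next notion lets us treat relaxations of $P(A)$ and subsets of $M^*(A)$ together.

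\begin{definition}\label{de:cert}
An \emph{$\varepsilon$-certificate system of size}~$r$ for~$A$ is a family of $r\times r$ matrices $\rho(x)\succeq0$, $x\in\SOL(A)$, with the following property. For every $f\in[-1,1]^T$ with $\opt_A(f)\le0$, there is $Z\succeq0$ such that
\[
\varepsilon-\langle f,\phi(x)\rangle=\tr(Z\rho(x))\qquad\forall x\in\SOL(A).
\]
The system is \emph{linear} if all $\rho(x)$ are diagonal.
\end{definition}

The following is the usual factorization argument~\cite{Yan,FMPTW,GPT}.

\begin{proposition}\label{pr:factor}
Let $Q$ have a semidefinite description of size~$r$.
\begin{enumerate}
\item[(a)] Suppose that $Q\supseteq P(A)$ and $\sup_{u\in Q}\langle f,u\rangle\le\opt_A(f)+\varepsilon$ for all $f\in[-1,1]^T$. Then $A$ has an $\varepsilon$-certificate system of size $r+1$.
\item[(b)] Suppose that $Q\subseteq M^*(A)$ and that for each $f\in[-1,1]^T$ some $d\in Q$ satisfies $B_A(f+d)\le\opt_A(f)+\varepsilon$. Then $A$ has an $\varepsilon$-certificate system of size $r+|A|+2$.
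\end{enumerate}
If the description is linear, so is the system.
\end{proposition}
\begin{proof}
Let $\psi$ be an affine function that is nonnegative on~$Q$. Restrict the cone of semidefinite (or nonnegative diagonal) matrices to its smallest face containing all feasible~$Y$. Slater's condition then holds. By conic duality, there are $Z\succeq0$ and $\lambda\ge0$ such that
\begin{equation}\label{eq:farkas}
\psi(u)=\tr(ZY)+\lambda\qquad\text{whenever $(u,Y)\in\mathcal L$ and $Y\succeq0$.}
\end{equation}
In the linear case, $Z$ can be taken diagonal.

For~(a), choose $Y(x)\succeq0$ with $(\phi(x),Y(x))\in\mathcal L$, put $\rho(x)=Y(x)\oplus1$, and apply~\eqref{eq:farkas} to $\psi(u)=\varepsilon-\langle f,u\rangle$.

For~(b), let $\opt_A(f)\le0$, take~$d$ as in the assumption, and write
\[
\varepsilon-\langle f,\phi(x)\rangle=\bigl(\varepsilon-B_A(f+d)\bigr)+\bigl(B_A(f+d)-\langle f+d,\phi(x)\rangle\bigr)+\langle d,\phi(x)\rangle .
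\]
The first term is a nonnegative constant. The second is a combination of the functions $\phi_t(x)$, $t\in A$, with nonnegative coefficients. By~\eqref{eq:farkas} for $\psi(u)=\langle u,\phi(x)\rangle$, the third is $\tr(Z(x)Y)+\lambda(x)$, where $Y$ depends only on~$d$. Hence we can take $\rho(x)=1\oplus\operatorname{diag}(\phi_t(x))_{t\in A}\oplus Z(x)\oplus\lambda(x)$.
\end{proof}

\subsection{Dynamic Programming}

\begin{definition}
A \emph{table} for~$A$ is a set $\mathcal P$ of partial assignments such that every $x\in\SOL(A)$ has a tree decomposition, possibly depending on~$x$, with $x[J]\in\mathcal P$ for all its bags~$J$. The least size of a table is $\DP(A)$.
\end{definition}

\begin{example}
Let $(V,C)$ be the cycle $1,2,3,4$, let $D=\{0,\dots,q\}$, and allow the pairs that contain a zero. Every solution has $x_1=x_3=0$ or $x_2=x_4=0$. Using the bags $\{1,2,3\},\{1,3,4\}$ in the first case and $\{1,2,4\},\{2,3,4\}$ in the second gives $\DP(A)=O(q)$. Any single decomposition needs at least $q^2$ entries.
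\end{example}

The upper bound in~\eqref{eq:main} is the standard passage from dynamic programs to LPs~\cite{MRC,WJ,KK}.

\begin{theorem}\label{th:upper}
Both $\xc(P(A))$ and $\xc(M^*(A))$ are $O(\DP(A))$.
\end{theorem}
\begin{proof}
Let $\mathcal P$ be a smallest table, so that each entry is a restriction of a solution. A bag contained in an adjacent bag can be merged into it. We may therefore use only decompositions with distinct bags, and there are $O(1)$ of these.

For each such decomposition and each of its bags~$J$, introduce a nonnegative measure on $\mathcal P\cap D^J$. Require adjacent bags to have equal marginals on their intersection. All bags of one decomposition then have the same total mass, and we require these masses to sum to one over the decompositions. Define $u\in\R^T$ by adding, over the decompositions, the marginals on the scopes.

By the junction tree theorem~\cite{WJ}, the measures of one decomposition are the marginals of a measure on~$D^V$. This measure is supported on $\SOL(A)$ because each scope lies in a bag. Hence $u\in P(A)$. Conversely, each $\phi(x)$ with $x\in\SOL(A)$ is obtained from point masses. This describes $P(A)$ with $O(|\mathcal P|)$ nonnegative variables. Finally, $d\in M^*(A)$ means $\min_{u\in P(A)}\langle d,u\rangle\ge0$, and the dual of this LP describes $M^*(A)$ with one more inequality.
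\end{proof}

\subsection{Obstructions to Small Tables}

\begin{definition}
A family $\F\subseteq2^V$ is \emph{deficient} if it contains~$\emptyset$, is closed under taking subsets, and does not contain all bags of any tree decomposition. A distribution~$\nu$ on~$D^V$ is \emph{$(\F,\tau)$-spread} if
\[
\Pr_{x\sim\nu}\bigl[x[J]=a\bigr]\le1/\tau\qquad\text{for all $J\notin\F$ and $a\in D^J$.}
\]
\end{definition}

The next proposition uses the idea of selecting one bag from each decomposition, which comes from~\cite{ANS}.

\begin{proposition}\label{pr:spread}
For every~$A$, there are a deficient family~$\F$ and an $(\F,\tau)$-spread distribution on $\SOL(A)$ with $\tau=\Omega(\DP(A))$.
\end{proposition}
\begin{proof}
For deficient~$\F$, let $\tau_\F$ be the least total weight of a nonnegative weighting~$\lambda_\F$ of partial assignments such that $\sum_{J\notin\F}\lambda_\F(x[J])\ge1$ for all $x\in\SOL(A)$. This LP is feasible because $V\notin\F$. An optimal dual solution, divided by~$\tau_\F$, is an $(\F,\tau_\F)$-spread distribution on $\SOL(A)$.

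Let $\mathcal P$ consist of all restrictions of the partial assignments~$a$ with $\lambda_\F(a)\ge2^{-n}$ for some deficient~$\F$. Then $|\mathcal P|\le4^n\sum_\F\tau_\F$. For a solution~$x$, the family $\F_x=\{J\mid x[J]\in\mathcal P\}$ contains~$\emptyset$ and is closed under subsets. If it were deficient, some $J\notin\F_x$ would satisfy $\lambda_{\F_x}(x[J])\ge2^{-n}$, which gives the contradiction $J\in\F_x$. Thus $\mathcal P$ is a table, and it suffices to take~$\F$ with the largest~$\tau_\F$.
\end{proof}

\section{Nonnegative WCSPs That Are Not Sums of Squares}\label{se:gadget}

Let $\Lambda$ be a finite set of \emph{labels}. A function on $\Lambda^V$ is \emph{$\F$-local} if it is a sum of functions of $z[J]$ with $J\in\F$. Let $\Sigma_\F$ be the cone of sums of squares of $\F$-local functions. This cone is closed: after choosing a basis of the local functions, it is the image of the semidefinite cone under a linear map that sends no non-zero semidefinite matrix to zero. The goal of this section is the following.

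\begin{theorem}\label{th:gadget}
For every deficient~$\F$, there are a finite set~$\Lambda$ and a function $h(z)=\sum_{S\in C}h_S(z[S])$ on~$\Lambda^V$ such that $h\ge0$ and $h\notin\Sigma_\F$.
\end{theorem}

The difficulty is that a square contains terms that depend on $z[J\cup J']$ with $J,J'\in\F$, and $J\cup J'$ may be all of~$V$.

\begin{example}
Let $G$ be a triangle and let $\F$ consist of the sets of size at most two. A triple of vertices in a triangle-free graph has an edge pattern $(t_1,t_2,t_3)\in\{0,1\}^3$ other than $(1,1,1)$, so $h=2-t_1-t_2-t_3$ is nonnegative. The values of a quadratic polynomial on these seven patterns determine its value on the eighth, where $h=-1$. Hence $h$ is not a sum of squares of affine functions of the pattern.
\end{example}

We generalize this extrapolation in~\S\ref{se:models} and~\S\ref{se:signed}. In~\S\ref{se:symmetric} and~\S\ref{se:gadgetproof}, we show that in a sufficiently symmetric CSP, arbitrary local functions do no better than functions of patterns.

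Two cases can be removed at once. Suppose first that a subset~$J$ of a scope is not in~$\F$. Take $\Lambda=\{0,1\}$ and $h=\prod_{v\in J}z_v$. With the other variables fixed, every $\F$-local function has alternating sum zero over $\{0,1\}^J$. If it vanishes wherever $h$ does, it therefore vanishes everywhere, so $h\notin\Sigma_\F$.

Second, some component of~$G$ has no decomposition with bags in~$\F$. It suffices to treat this component, because fixing the other variables preserves sums of squares of local functions. For the rest of this section, we thus assume that $G$ is connected and $\F$ contains all singletons and edges. In particular, $n\ge2$.

\subsection{Rules and Models}\label{se:models}

A \emph{region} is a non-empty set $K\subseteq V$ that is connected in~$G$. Its \emph{support} is the set $N(K)$ of its neighbors outside~$K$. The support of an edge is the set of its two ends. Edges and regions, regarded as distinct objects, are called \emph{atoms}. The region~$V$ is the only atom with empty support. Informally, a region stands for the claim that an assignment to $N(K)$ can be extended to~$K$.

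For each region~$K$ and each non-empty $L\subseteq K$, we have a \emph{rule} $(K,L)$. Its \emph{conclusion} is~$K$, and its \emph{bag} is $L\cup N(K)$. Its \emph{premises} are the components of $K-L$ and the edges that meet~$K$ but not $K-L$. Since $K$ is connected and $G$ has no isolated vertex,
\begin{equation}\label{eq:supports}
\text{the support of each premise meets $L$, and the union of these supports is the bag.}
\end{equation}

Let $W$ be a set of \emph{points}, each colored by a variable. A \emph{$J$-tuple} in~$W$ is a map $z\colon J\to W$ such that $z_v$ has color~$v$. A \emph{model} on~$W$ is a set of \emph{facts} $(a,z)$, where $a$ is an atom with some support~$J$ and $z$ is a $J$-tuple, such that:
\begin{itemize}
\item if all premises of a rule are facts at the restrictions of a tuple on its bag, then so is its conclusion;
\item the atom~$V$ is not a fact.
\end{itemize}
By the rule $(V,V)$, no $V$-tuple in a model has all edges as facts. Any subset of~$W$ \emph{induces} a model, which consists of the facts whose points lie in the subset.

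Recording such partial extensions in order to obtain amalgamation is a known device in the study of universal structures~\cite{CSS,HN}. We prove the version that we need.

\begin{proposition}\label{pr:amalg}
Let two models on $W_1$ and~$W_2$ induce the same colors and facts on $W_1\cap W_2$. Then some model on $W_1\cup W_2$ induces both of them and has no additional edge facts.
\end{proposition}
\begin{proof}
Let $\Delta_0$ be the union of the two sets of facts. Obtain $\Delta$ by adding the conclusions of all rule applications whose premises lie in~$\Delta_0$.

We first show that $\Delta$ is closed under the rules. Let the premises of $(K,L)$ at~$z$ lie in~$\Delta$. Each component~$K'$ of $K-L$ whose fact is not in~$\Delta_0$ was obtained from~$\Delta_0$ by a rule $(K',L_{K'})$, at a tuple extending $z[N(K')]$. The sets $L_{K'}$ are disjoint, so these tuples combine with~$z$ into one tuple. Different components are not adjacent. Hence all premises of the rule $(K,L\cup\bigcup L_{K'})$ at the combined tuple lie in~$\Delta_0$, and its conclusion lies in~$\Delta$.

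Next, let the premises of $(K,L)$ at~$z$ lie in~$\Delta_0$ and let $z[N(K)]$ lie in~$W_1$. We show that the conclusion is a fact of~$W_1$. Put $L_1=\{v\in L\mid z_v\in W_1\}$, and let $K'$ be a component of $K-L_1$. Then $z[N(K')]$ lies in~$W_1$. We distinguish two cases:
\begin{itemize}
\item If $K'\cap L=\emptyset$, then $K'$ is a premise of $(K,L)$, so $(K',z[N(K')])\in\Delta_0$.
\item If $L'=K'\cap L\ne\emptyset$, every premise of $(K',L')$ is a premise of $(K,L)$. By~\eqref{eq:supports}, each of them involves a point outside~$W_1$ and so is a fact of~$W_2$. Again by~\eqref{eq:supports}, the rule applies within~$W_2$, so $(K',z[N(K')])\in\Delta_0$.
\end{itemize}
In both cases $(K',z[N(K')])$ is a fact of~$W_1$, because the models agree on their intersection. If $L_1=\emptyset$, this is the claim. Otherwise the claim follows by applying the rule $(K,L_1)$ in~$W_1$.

The same argument applies to~$W_2$. Taking $K=V$ shows that $V$ is not a fact of~$\Delta$.
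\end{proof}

\subsection{Extrapolation from States}\label{se:signed}

A \emph{state} is a set of atoms that is closed under the rules and does not contain~$V$. For a set~$\sigma$ of atoms, $\sigma|J$ denotes its atoms with support contained in~$J$.

Let $\omega$ be the smallest set of atoms that contains all edges and is closed under the rules \emph{whose bags lie in~$\F$}. For each region $K\in\omega$, the graph formed by the edges meeting~$K$ has a tree decomposition with bags in~$\F$ whose root contains $N(K)$. This follows by induction: take the bag of a rule deriving~$K$ as the root and attach the decompositions of the regions among its premises. Since $\F$ is deficient, $V\notin\omega$.

The set $\omega$ is not a state, because it violates the rule $(V,V)$. However, any two members of~$\F$ see it as a signed combination of states, and the combination is the same for all pairs.

\begin{proposition}\label{pr:signed}
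\begin{enumerate}
\item[(a)] For all $J,J'\in\F$, some state~$\sigma_0$ satisfies $\sigma_0|J=\omega|J$ and $\sigma_0|J'=\omega|J'$.
\item[(b)] There are real numbers $c_\sigma$, indexed by states, such that for all $J,J'\in\F$ and every real function~$\Psi$,
\begin{equation}\label{eq:signed}
\sum_\sigma c_\sigma\,\Psi(\sigma|J,\sigma|J')=\Psi(\omega|J,\omega|J').
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Regard~$J$ as a set of points, with $v$ colored by~$v$. Then $\omega|J$ is a model on~$J$, since a rule that applies within~$J$ has its bag in~$\F$. Combine the models on $J$ and~$J'$ by Proposition~\ref{pr:amalg}. By~\eqref{eq:supports}, the atoms that are facts of the combined model form the required state.

(b) Let $\cl(\beta)$ be the closure of a set~$\beta$ of atoms under all rules. For a state~$\sigma$, let $\ex(\sigma)$ be the set of its atoms that are not the conclusion of a rule with premises in~$\sigma$. The premises of a rule are edges or proper subsets of its conclusion, so $\cl(\ex(\sigma))=\sigma$ by induction. Also, $\cl(\beta)=\sigma$ implies $\ex(\sigma)\subseteq\beta$. Define~$c$ by downward induction on inclusion so that, for each state~$\sigma$,
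\begin{equation}\label{eq:mobius}
\sum_{\sigma'\supseteq\sigma}c_{\sigma'}=
\begin{cases}1&\text{if $\ex(\sigma)\subseteq\omega$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Every function of $(\sigma|J,\sigma|J')$ is a linear combination of indicators of conditions $\beta\subseteq\sigma$, where each atom of~$\beta$ has support in~$J$ or in~$J'$. It thus suffices to show, for such~$\beta$, that $\sum_{\sigma\supseteq\beta}c_\sigma$ is~$1$ if $\beta\subseteq\omega$ and $0$ otherwise. Take $\sigma_0$ from~(a). An atom of~$\beta$ belongs to~$\omega$ if and only if it belongs to~$\sigma_0$.

If $\beta\subseteq\omega$, then $\cl(\beta)\subseteq\sigma_0$, so $\cl(\beta)$ is a state. As $\ex(\cl(\beta))\subseteq\beta\subseteq\omega$, the sum is~$1$ by~\eqref{eq:mobius}.

Now let $\beta\not\subseteq\omega$. If $\cl(\beta)$ is not a state, the sum is empty. Otherwise suppose that $\ex(\cl(\beta))\subseteq\omega$. Being a subset of~$\beta$, this set then lies in~$\sigma_0$, and hence so does its closure $\cl(\beta)$. This gives $\beta\subseteq\omega$, a contradiction. So the sum is~$0$ by~\eqref{eq:mobius}.
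\end{proof}

\subsection{A Symmetric Unsatisfiable CSP}\label{se:symmetric}

A \emph{type} is a pair $(J,t)$ with $t=\sigma|J$ for some state~$\sigma$. A \emph{box} of type $(J,t)$ in a model is a finite set~$X$ of points, with color set~$J$, such that a pair $(a,z)$ with $z$ in~$X$ is a fact exactly when $a\in t$. It is an \emph{$m$-box} if it has $m$ points of each color in~$J$. For $I\subseteq J$, the points with colors in~$I$ form a box $X[I]$ of type $(I,t|I)$. Two boxes of the same type are \emph{adjacent} if their union is also a box of this type. A \emph{box map} is a color-preserving bijection between two boxes of the same type.

To turn box maps into symmetries of a finite CSP, we use the following result.

\begin{theorem}[{Herwig and Lascar~\cite[Theorem~3.2]{HL}}]\label{th:HL}
Let $\mathbf G$ and $\mathbf W$ be finite structures in a finite relational language, and let $\mathcal I$ be a set of isomorphisms between induced substructures of~$\mathbf W$. Suppose that $\mathbf W$ is an induced substructure of a possibly infinite structure that admits no homomorphism from~$\mathbf G$ and in which every member of~$\mathcal I$ extends to an automorphism. Then there is a finite structure with the same properties.
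\end{theorem}

\begin{proposition}\label{pr:symmetric}
For every $m\ge2$, there are a finite model~$W$, a finite set $\Lambda\supseteq W$ with relations $R_e\subseteq\Lambda^e$ for $e\in E$, and $m$-boxes $X^{\sigma,U}\subseteq W$ of type $(V,\sigma)$ for all states~$\sigma$ and $U\in\F$, such that:
\begin{enumerate}
\item[(a)] The set $X^{\sigma,U}[U]$ depends only on $U$ and $\sigma|U$.
\item[(b)] If $U\subseteq J$ and $\sigma|J=\sigma'|J$, one can pass from $X^{\sigma,U}[J]$ to $X^{\sigma',U}[J]$ in fewer than $2^n$ steps between adjacent $m$-boxes of~$W$, keeping the points with colors in~$U$ fixed.
\item[(c)] No $z\in\Lambda^V$ satisfies $z[e]\in R_e$ for all $e\in E$. An $e$-tuple~$z$ in~$W$ lies in~$R_e$ exactly when $(e,z)$ is a fact.
\item[(d)] Every box map in~$W$ extends to an automorphism of $(\Lambda,(R_e)_{e\in E})$.
\end{enumerate}
\end{proposition}
\begin{proof}
A box of type $(V,\sigma)$ is itself a model. By Proposition~\ref{pr:amalg}, it can be attached to any model along a box of type $(I,\sigma|I)$. Start from the empty model and repeat this countably often. We obtain a model~$W_\infty$ in which, for all $I$ and~$\sigma$, every box of type $(I,\sigma|I)$ extends to a box of type $(V,\sigma)$ by adding $m$ points of each color outside~$I$. For each type $(U,t)$ with $U\in\F$, choose one $m$-box of this type. Extend it to $X^{\sigma,U}$ for every~$\sigma$ with $\sigma|U=t$. This gives~(a).

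We claim that two $m$-boxes $X,X'\subseteq W_\infty$ of the same type $(J,t)$ with $X[U]=X'[U]$ are joined as in~(b) in at most $2^{|J-U|}-1$ steps. This is trivial for $J=U$. Otherwise choose $v\in J-U$. By induction, there is such a sequence $Y_0,\dots,Y_\ell$ from $X[J-\{v\}]$ to $X'[J-\{v\}]$. For $1\le i\le\ell$, extend the box $Y_{i-1}\cup Y_i$ to type $(J,t)$ by a set~$Z_i$ of $m$ points of color~$v$. Put $Z_0=X[\{v\}]$ and $Z_{\ell+1}=X'[\{v\}]$, and consider
\[
Y_0\cup Z_0,\quad Y_0\cup Z_1,\quad Y_1\cup Z_1,\quad Y_1\cup Z_2,\quad\dots,\quad Y_\ell\cup Z_{\ell+1}.
\]
The steps that change $Y$ join adjacent boxes by the choice of~$Z_i$. The steps that change $Z$ do so because a tuple has at most one point of color~$v$. There are $2\ell+1$ steps, which proves the claim. Let $W$ be the model induced on the finitely many boxes needed for (a) and~(b).

Let $\mathbf W$ be the structure on~$W$ with one binary relation for each edge~$e$, given by the facts of~$e$. Let $\mathbf G$ be the structure on~$V$ whose relation for~$e$ contains only the pair~$e$ itself. Let $\mathcal I$ be the set of box maps in~$W$. Statements (c) and~(d) follow from Theorem~\ref{th:HL} once we exhibit the infinite structure.

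Take one copy of~$W$ for each element~$\gamma$ of the free group with generating set~$\mathcal I$. For $p\in\mathcal I$ and $w$ in the domain of~$p$, identify the point~$w$ of copy~$\gamma p$ with the point $p(w)$ of copy~$\gamma$. The copies are arranged along a tree. If we add them in order of distance from the identity, each new copy meets the earlier ones in a single box, on which the facts agree. By Proposition~\ref{pr:amalg}, their union therefore carries a model that induces each copy and has only the edge facts of the copies. Its edge relations admit no homomorphism from~$\mathbf G$. Left multiplication by~$p$ permutes the copies and respects the identifications, so it is an automorphism of the edge relations. On the identity copy, it extends~$p$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:gadget}}\label{se:gadgetproof}

The averaging below is a finite version of an idea used for exchangeable arrays~\cite{Aldous} and for representations of automorphism groups~\cite{Tsankov}.

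\begin{proof}
Apply Proposition~\ref{pr:symmetric} with a large~$m$ and put
\[
h(z)=|\{e\in E\mid z[e]\notin R_e\}|-1,
\qquad
\bar h(\sigma)=|E-\sigma|-1 .
\]
The function $h$ is a sum of functions on scopes. By Proposition~\ref{pr:symmetric}(c), it is nonnegative and equals $\bar h(\sigma)$ on every $V$-tuple in a box of type $(V,\sigma)$.

For contradiction, let $h=\|g\|^2$, where $g\colon\Lambda^V\to\R^d$ has $\F$-local coordinates. Fix $o\in\Lambda^V$ and define
\[
g_J(z[J])=\sum_{I\subseteq J}(-1)^{|J-I|}\,g(z[I],o[V-I]).
\]
Then $g_J=0$ for $J\notin\F$, and $g=\sum_{J\in\F}g_J$. Since $h\le n^2$, we have $\|g_J\|\le\kappa=2^nn$ everywhere. This bound, like all constants below, is independent of $m$, $\Lambda$ and~$d$.

Let $\Gamma$ be the automorphism group of $(\Lambda,(R_e))$. Let $\mathcal H$ be the space of maps $\Gamma\to\R^d$, with the inner product averaged over~$\Gamma$. For a $J$-tuple~$b$ in~$W$, define $\hat g_J(b)\in\mathcal H$ by $\gamma\mapsto g_J(\gamma b)$. By Proposition~\ref{pr:symmetric}(d), a box map~$p$ extends to an element of~$\Gamma$. Right translation by this element is an isometry of~$\mathcal H$ that sends
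\begin{equation}\label{eq:isometry}
\hat g_J(b)\ \longmapsto\ \hat g_J(p(b))\qquad\text{for all $J$ and all $J$-tuples $b$ in the domain of $p$.}
\end{equation}

\emph{Step 1: averages over adjacent boxes are close.}
Let $X$ be an $m$-box with color set $J\in\F$, and let $a$ be an $I$-tuple in~$X$. Write $\avg(X,a)$ for the mean of $\hat g_J(b)$ over the $J$-tuples~$b$ in~$X$ that extend~$a$. Let $X'$ be an adjacent $m$-box that also contains~$a$.

Consider the pairs $(b,b')$ of extensions of~$a$ in $X\cup X'$ that differ in every color of $J-I$. Any two such pairs are related by a box map. By~\eqref{eq:isometry}, they all have the same inner product $\langle\hat g_J(b),\hat g_J(b')\rangle=s$. If $b$ and~$b'$ are drawn independently, each from $X$ or from~$X'$, they form such a pair with probability at least $1-n/m$. Hence both squared norms and the inner product of the two averages are within $2\kappa^2n/m$ of~$s$. It follows that
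\begin{equation}\label{eq:close}
\|\avg(X,a)-\avg(X',a)\|^2\le8\kappa^2n/m .
\end{equation}

\emph{Step 2: $\bar h$ is nearly a sum of squares of local functions of the state.}
For an $m$-box~$Y$ with color set $J\in\F$ and for $U\subseteq J$, let $y_U(Y)$ be the map
\[
a\ \longmapsto\ \sum_{I\subseteq U}(-1)^{|U-I|}\avg(Y,a[I])
\]
on the $U$-tuples in~$Y$. We measure such maps by their root mean square norm.

Let $X$ be an $m$-box of type $(V,\sigma)$, and let $z$ be a uniform $V$-tuple in~$X$. Automorphisms preserve~$h$, so $\|\sum_J\hat g_J(z[J])\|^2=\bar h(\sigma)$ for every~$z$. By~\eqref{eq:ES}, the $U$-component of $z\mapsto\hat g_J(z[J])$ is $y_U(X[J])$ if $U\subseteq J$, and zero otherwise. Orthogonality gives
\begin{equation}\label{eq:parseval}
\bar h(\sigma)=\sum_{U\in\F}\ \Bigl\|\sum_{J\in\F,\ J\supseteq U}y_U(X[J])\Bigr\|^2 .
\end{equation}
By~\eqref{eq:isometry}, each term of the outer sum is the same for all $m$-boxes of type $(V,\sigma)$. We evaluate the term of~$U$ at $X=X^{\sigma,U}$.

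Number the points of each color in $X^{\sigma,U}[U]$ by $1,\dots,m$. By Proposition~\ref{pr:symmetric}(a), we can do so once for each type $(U,\sigma|U)$. For fixed~$U$, all vectors $y_U(X^{\sigma,U}[J])$ now lie in one space, namely that of maps $\{1,\dots,m\}^U\to\mathcal H$. Their norms are $O(1)$. By Proposition~\ref{pr:symmetric}(b) and~\eqref{eq:close}, replacing~$\sigma$ by a state with the same restriction to~$J$ changes $y_U(X^{\sigma,U}[J])$ by $O(m^{-1/2})$.

For each type $(J,t)$ with $J\in\F$, choose one state~$\sigma$ with $\sigma|J=t$ and put $y_{U,J}(t)=y_U(X^{\sigma,U}[J])$. Then, for every state~$\sigma$, equation~\eqref{eq:parseval} becomes
\begin{equation}\label{eq:approx}
\bar h(\sigma)=\sum_{U\in\F}\ \Bigl\|\sum_{J\in\F,\ J\supseteq U}y_{U,J}(\sigma|J)\Bigr\|^2+O(m^{-1/2}).
\end{equation}

\emph{Step 3: extrapolation.}
Multiply~\eqref{eq:approx} by the numbers~$c_\sigma$ of Proposition~\ref{pr:signed}, which do not depend on~$m$, and sum over~$\sigma$. Every edge lies in~$\F$ and in~$\omega$, so by~\eqref{eq:signed} the left-hand side becomes~$-1$. On the right, expand the squares and apply~\eqref{eq:signed} to each inner product. The vectors $y_{U,J}(\omega|J)$ are defined by Proposition~\ref{pr:signed}(a), and we obtain
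\[
-1=\sum_{U\in\F}\ \Bigl\|\sum_{J\in\F,\ J\supseteq U}y_{U,J}(\omega|J)\Bigr\|^2+O(m^{-1/2}).
\]
This is impossible for large~$m$.
\end{proof}

\section{From Sums of Squares to Arbitrary Certificates}\label{se:lifting}

A \emph{labeling} is a map $\pi\in\Lambda^{V\times D}$. It sends $x\in D^V$ to $\pi(x)=(\pi_{v,x_v})_{v\in V}\in\Lambda^V$. Throughout this section, $\pi$ is a uniform labeling and $x$ is drawn independently from an $(\F,\tau)$-spread distribution~$\nu$. For each fixed~$x$, the assignment $\pi(x)$ is uniform on~$\Lambda^V$.

We follow the strategy of Lee, Raghavendra and Steurer~\cite{LRS}: a separating functional is tested against a low-degree matrix polynomial, and random restriction makes this polynomial nearly local. We adapt it to arbitrary spread distributions. To avoid a loss in the exponent, we discard the assignments whose matrices have large trace.

Let $\mu\colon\Lambda^V\to[-1,1]$ satisfy
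\begin{equation}\label{eq:mu}
\E_z\bigl[\mu(z)g(z)^2\bigr]\ge0\qquad\text{for every $\F$-local $g$,}
\end{equation}
where $z$ is uniform on~$\Lambda^V$.

\begin{proposition}\label{pr:tail}
Let $0<\delta\le1$ and $s>0$. Let $r\times r$ matrices $\rho(x)$ satisfy $0\preceq\rho(x)\preceq sI$ and $\E_x\rho(x)\preceq I$. Put $F(\pi)=\E_x[\mu(\pi(x))\rho(x)]$. Then
\[
\Pr_\pi\bigl[\lambda_{\min}(F(\pi))<-\delta\bigr]\le c_1r\exp\bigl(-c_2(\tau/s)^{1/n}\bigr),
\]
where $c_1,c_2>0$ depend only on $n$ and~$\delta$.
\end{proposition}
\begin{proof}
Denote the probability by~$p$, and note that $-I\preceq F\preceq I$. Suppose that an integer $k\ge1$ satisfies
\begin{equation}\label{eq:k}
\theta^2:=s(nk+1)^n/\tau\le\delta^2/36 .
\end{equation}
Let $R=(I-F)^k$ and $\eta=\E\|R\|^2$, where $\|\cdot\|$ is the Frobenius norm. Each entry of~$F$ is a sum of functions of $n$ coordinates of~$\pi$. Hence the orthogonal decomposition $R=\sum_\alpha R_\alpha$ involves only sets $\alpha\subseteq V\times D$ with $|\alpha|\le nk$.

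Put $J(\alpha,x)=\{v\mid(v,x_v)\in\alpha\}$. Such a set~$\alpha$ contains the graphs of at most $(nk+1)^n$ partial assignments. Since $\nu$ is spread,
\[
\Pr_x\bigl[J(\alpha,x)\notin\F\bigr]\le(nk+1)^n/\tau .
\]
Write $\rho(x)^{1/2}R=u+u'$, where $u$ is the sum of the terms $\rho(x)^{1/2}R_\alpha$ with $J(\alpha,x)\in\F$. By orthogonality in~$\pi$,
\[
\E\|u\|^2\le\E_\pi\tr\bigl(R\,\E_x[\rho(x)]\,R\bigr)\le\eta,
\qquad
\E\|u'\|^2\le s\sum_\alpha\Pr_x\bigl[J(\alpha,x)\notin\F\bigr]\,\E\|R_\alpha\|^2\le\theta^2\eta .
\]
Fix~$x$ and all coordinates of~$\pi$ other than the $(v,x_v)$. Each entry of~$u$ is then an $\F$-local function of~$\pi(x)$. By~\eqref{eq:mu}, we get $\E[\mu(\pi(x))\|u\|^2]\ge0$. The Cauchy--Schwarz inequality now yields
\[
\E\tr(RFR)=\E\bigl[\mu(\pi(x))\|u+u'\|^2\bigr]\ge-(2\theta+\theta^2)\eta\ge-\delta\eta/2 .
\]
Equivalently, $\E\tr\psi(F)\ge0$ for $\psi(t)=(t+\delta/2)(1-t)^{2k}$.

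On $[-1,1]$ we have $\psi(t)\le2(1+\delta/2)^{2k}$, and for $t<-\delta$ we have $\psi(t)\le-(\delta/2)(1+\delta)^{2k}$. Summing over the eigenvalues of~$F$ gives
\[
p\le\frac{4r}{\delta}\Bigl(\frac{1+\delta/2}{1+\delta}\Bigr)^{2k}.
\]
This also holds trivially for $k=0$. Take the largest $k\ge1$ satisfying~\eqref{eq:k}, or $k=0$ if there is none. Then $k\ge\frac1n(\delta^2\tau/(36s))^{1/n}-2$, and the claim follows.
\end{proof}

\begin{theorem}\label{th:lifting}
Let $H\colon\Lambda^V\to[0,1]$ satisfy $H\notin\Sigma_\F$. Suppose that $r\times r$ matrices $Z(\pi),\rho(x)\succeq0$ satisfy
\[
H(\pi(x))=\tr(Z(\pi)\rho(x))
\]
for all labelings~$\pi$ and all~$x$ in the support of~$\nu$. Then $\tau=O(r\log^n(2r))$. If all $\rho(x)$ are diagonal, then $\tau=O(r)$. The constants depend only on $n$, $\F$ and~$H$.
\end{theorem}
\begin{proof}
As $\Sigma_\F$ is a closed convex cone, there is $\mu\colon\Lambda^V\to[-1,1]$ that satisfies~\eqref{eq:mu} and $\E_z[\mu H]=-4\delta$ for some $\delta\in(0,1/4]$.

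Restrict all matrices to the range of $\bar\rho=\E_x\rho(x)$, which contains the range of each $\rho(x)$. Then replace $\rho$ by $\bar\rho^{-1/2}\rho\bar\rho^{-1/2}$ and $Z$ by $\bar\rho^{1/2}Z\bar\rho^{1/2}$. This preserves the factorization, keeps diagonal matrices diagonal, and does not increase~$r$. We may therefore assume that
\[
\E_x\rho(x)=I,\qquad \tr Z(\pi)=\E_xH(\pi(x))\le1 .
\]

For the general case, let $\rho'(x)=\rho(x)$ if $\tr\rho(x)\le4r$, and $\rho'(x)=0$ otherwise. By Markov's inequality, the first case has probability at least~$3/4$. Define~$F$ from~$\rho'$ as in Proposition~\ref{pr:tail}. Since $\pi(x)$ is uniform for each~$x$,
\[
\E_\pi\tr(ZF)=-4\delta\Pr_x[\tr\rho(x)\le4r]\le-3\delta .
\]
On the other hand, $\tr(ZF)\ge-1$ always, and $\tr(ZF)\ge-\delta$ whenever $\lambda_{\min}(F)\ge-\delta$. Hence $\Pr[\lambda_{\min}(F)<-\delta]\ge2\delta$. Proposition~\ref{pr:tail} with $s=4r$ gives
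\[
2\delta\le c_1r\exp\bigl(-c_2(\tau/(4r))^{1/n}\bigr),
\]
that is, $\tau=O(r\log^n(2r))$.

In the diagonal case, let $\rho_i$ and $Z_i$ be the diagonal entries, and put $s_i=\max_x\rho_i(x)$. From $H\le1$ we get $Z_i\le1/s_i$. Let $F_i=\E_x[\mu(\pi(x))\rho_i(x)]$, so that $F_i\ge-1$. Proposition~\ref{pr:tail} for $1\times1$ matrices gives $\Pr[F_i<-\delta]=O(s_i/\tau)$, because $t\exp(-c_2t^{1/n})$ is bounded for $t>0$. Therefore
\[
-4\delta=\sum_i\E[Z_iF_i]\ge-\delta-\sum_i\frac{\Pr[F_i<-\delta]}{s_i}\ge-\delta-O(r/\tau),
\]
and $\tau=O(r)$.
\end{proof}

\section{Optimality of Dynamic Programming}\label{se:main}

\subsection{Arbitrary Hard Constraints}

We can now prove the main result.

\begin{theorem}\label{th:main}
For every hypergraph $(V,C)$, there are constants $c,\varepsilon>0$ such that the following hold for every finite domain and every satisfiable CSP~$A$:
\begin{enumerate}
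\item[(a)] Every linear $\varepsilon$-certificate system for~$A$ has size at least $c\,\DP(A)$.
\item[(b)] Every $\varepsilon$-certificate system for~$A$ has size at least $c\,\DP(A)/\log^n(2\DP(A))$.
\end{enumerate}
In particular,
\[
\Omega\Bigl(\frac{\DP(A)}{\log^n(2\DP(A))}\Bigr)\ \le\ \xcp(P(A))\ \le\ \xc(P(A))\ =\ \Theta(\DP(A)).
\]
\end{theorem}
\begin{proof}
For each of the finitely many deficient families~$\F$, take a function~$h^\F$ from Theorem~\ref{th:gadget}. Scale it so that $h^\F\le1/2$ and all its weights lie in $[-1,1]$. Since the cones $\Sigma_\F$ are closed, some $\varepsilon\in(0,1/2]$ satisfies $h^\F+\varepsilon\notin\Sigma_\F$ for all~$\F$. These choices depend only on $(V,C)$.

Given~$A$, Proposition~\ref{pr:spread} provides a deficient~$\F$ and an $(\F,\tau)$-spread distribution on $\SOL(A)$ with $\tau=\Omega(\DP(A))$. Write $h=h^\F$. For each labeling~$\pi$, define $f^\pi\in[-1,1]^T$ by
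\[
f^\pi_S(k)=-h_S\bigl((\pi_{v,k_v})_{v\in S}\bigr).
\]
Then $\langle f^\pi,\phi(x)\rangle=-h(\pi(x))\le0$ for all~$x$. An $\varepsilon$-certificate system of size~$r$ thus gives matrices $Z(\pi)\succeq0$ with
\[
\varepsilon+h(\pi(x))=\tr(Z(\pi)\rho(x))\qquad\forall x\in\SOL(A).
\]
Apply Theorem~\ref{th:lifting} to $H=h+\varepsilon$. In the linear case it gives~(a). In general it gives $\DP(A)=O(r\log^n(2r))$, which implies~(b) because we may assume $r\le\DP(A)$. The last statement follows from Proposition~\ref{pr:factor}(a) with $Q=P(A)$ and from Theorem~\ref{th:upper}.
\end{proof}

By Proposition~\ref{pr:factor}(a), the same lower bounds hold for every relaxation with additive error at most~$\varepsilon$ on weights in $[-1,1]$.

\begin{corollary}
If the primal graph is complete and $A$ has $N$ solutions, then $\xc(P(A))=\Theta(N)$ and $\xcp(P(A))=\Omega(N/\log^n(2N))$.
\end{corollary}
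\begin{proof}
Every tree decomposition has the bag~$V$, so $\DP(A)=N$.
\end{proof}

For example, the convex hull of the edge sets of the triangles in \emph{any} tripartite graph needs a constant times as many inequalities as there are triangles.

\subsection{Treewidth and Super-Reparametrizations}

\begin{corollary}\label{co:tw}
Let $(V,C)$ have treewidth~$w$, and let $A=T$ and $|D|\ge2$. Then
\[
\xc(P(T))=\Theta(|D|^{w+1}),\qquad \xcp(P(T))=\Omega(|D|^{w+1}/\log^n|D|).
\]
If all scopes have size at most~$w$, both lower bounds also hold for every set $Q\subseteq M^*(T)$ as in Proposition~\ref{pr:factor}(b), with $\varepsilon$ from Theorem~\ref{th:main}. In particular, in this case $\xc(M^*(T))=\Theta(|D|^{w+1})$.
\end{corollary}
\begin{proof}
A decomposition of width~$w$ gives $\DP(T)=O(|D|^{w+1})$. Conversely, every assignment has a restriction to at least $w+1$ variables in any table. Each such entry is shared by at most a $|D|^{-w-1}$ fraction of the assignments, so $\DP(T)\ge|D|^{w+1}$. Now apply Theorem~\ref{th:main}.

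For the second part, use Proposition~\ref{pr:factor}(b) and note that $|T|=O(|D|^w)$ is of lower order. The set $Q=M^*(T)$ qualifies, since the weights with all entries equal to $\opt_T(f)/|C|$ are a super-reparametrization of~$f$ with a tight bound~\cite{DWG}. The upper bound is Theorem~\ref{th:upper}.
\end{proof}

\subsection{Entropic Width}

Let $\ent$ denote entropy in bits. For a random assignment~$\xi$ over a finite domain, put
\[
\ent_{\mathrm{bag}}(\xi)=\min_{\text{decompositions}}\ \max_{\text{bags }J}\ent(\xi[J]),
\qquad
\ent_{\mathrm{sc}}(\xi)=\max_{S\in C}\ent(\xi[S]).
\]
The \emph{entropic width} $\entw$ of $(V,C)$ is the supremum of $\ent_{\mathrm{bag}}(\xi)/\ent_{\mathrm{sc}}(\xi)$ over non-constant~$\xi$~\cite{ANS,FKZ}. The following extends the circuit bound of~\cite{FKZ} to all linear and semidefinite programs. The estimate of $\DP$ in its proof is a standard entropy argument, as in~\cite{ANS}.

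\begin{corollary}
Over all domains and all satisfiable CSPs with $|A|\le N$, the maxima of $\xc(P(A))$ and of $\xcp(P(A))$ are both $O(N^{\entw})$ and at least $N^{\entw-o(1)}$.
\end{corollary}
\begin{proof}
By Theorem~\ref{th:main}, it suffices to prove this for $\DP(A)$.

For the upper bound, let $\xi$ have the distribution from Proposition~\ref{pr:spread}. Each decomposition has a bag outside~$\F$, so $\ent_{\mathrm{bag}}(\xi)\ge\log_2\tau$. Also $\ent_{\mathrm{sc}}(\xi)\le\log_2N$. Hence $\tau\le N^{\entw}$.

For the lower bound, fix a non-constant~$\xi$ with rational probabilities, and let $t$ be a multiple of their common denominator. Let $X$ be the set of sequences of $t$ assignments whose empirical distribution is exactly that of~$\xi$. View each sequence as one assignment over the $t$-th power of the domain, and let $A$ consist of the tuples used by~$X$.

By symmetry, the restriction to~$J$ of a uniform element of~$X$ is uniform on the sequences with the empirical distribution of $\xi[J]$. Their number is at most $2^{t\ent(\xi[J])}$ and at least $2^{t\ent(\xi[J])-o(t)}$. Thus $|A|\le|C|\,2^{t\ent_{\mathrm{sc}}(\xi)}$. In any table, each $x\in X$ has an entry on a set~$J$ with $\ent(\xi[J])\ge\ent_{\mathrm{bag}}(\xi)$. Therefore $\DP(A)\ge2^{t\ent_{\mathrm{bag}}(\xi)-o(t)}$.

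Choose the largest admissible~$t$ with $|C|\,2^{t\ent_{\mathrm{sc}}(\xi)}\le N$. By continuity of entropy, rational distributions approach the supremum defining $\entw$, and the claim follows.
\end{proof}

\section{Summary and Discussion}

On a fixed hypergraph, one combinatorial quantity, the size of the smallest table, determines how large a linear or semidefinite formulation of a WCSP must be. This holds for each set of hard constraints separately. For super-reparametrizations, it means that the memory saved by omitting higher-order weight functions returns as the size of any description that is rich enough to close the gap for all weights.

The result has two limitations. First, it concerns programs whose constraints do not depend on the weights. It does not bound the running time of methods that generate cutting planes or improving directions for the weights at hand, such as the algorithm of~\cite{DWG}. Nor does it say how quickly a smallest table can be found.

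Second, the constants $c$ and~$\varepsilon$ depend on the hypergraph through Theorem~\ref{th:HL} and a separation argument, and we have no useful estimate of them. In particular, we do not settle the conjecture stated in~\cite{AFHMS} that the Boolean marginal polytope of every graph has extension complexity exponential in the treewidth. It also remains open whether the logarithmic factor in Theorem~\ref{th:main}(b) is necessary.

\end{document}
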